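\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb}
\newcommand{\U}{\mathrm{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\He}{\operatorname{He}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\V}{\mathbb{V}}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\begin{document}

\title{Random Beam Splitters\\ and the Gaussian Limit Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit profile of the one-dimensional random linear optical
network. That is, we consider a brickwork circuit of independent Haar
distributed $\U(2)$ gates on $n$ modes, and show that after
$\frac{2}{\pi^2}n^2(\log n+\tau)$ layers its total variation distance from Haar
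measure on $\U(n)$ tends to $\operatorname{erf}(e^{-\tau}/\sqrt8)$. Thus there
is a cutoff, its window has order exactly $n^2$, and the transition within the
window is Gaussian. The best previous bound gave convergence in Wasserstein
distance at depth $n^3$, up to logarithms. The proof combines a sharp rate of
decay for Fisher information with a description of the low spectrum of the
circuit in terms of free particles.
\end{abstract}

A linear optical network on $n$ modes is a unitary matrix assembled from
\emph{beam splitters}, which are elements of $\U(2)$ acting on two neighboring
modes. The standard random model is the \emph{brickwork circuit}
\begin{equation}\label{circuit}
U_t=g_t\cdots g_2g_1 .
\end{equation}
Here the layer $g_r$ has Haar distributed blocks on the modes
$(1,2),(3,4),\dots$ if $r$ is odd, and on $(2,3),(4,5),\dots$ if $r$ is even. A
mode left over at either end receives a uniform phase, and all blocks are
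independent. The same matrices describe random circuits of free fermions with
conserved particle number.

The law $\mu_t$ of $U_t$ converges to Haar measure, and one may ask how large $t$
must be. The question arises in boson sampling, where the hardness arguments of
Aaronson and Arkhipov~\cite{AA} assume a Haar distributed network. Shou, Iosue,
Wang, Galitski and Gorshkov~\cite{Shou} proved that $\mu_t$ is within $\delta$ of
Haar measure in Wasserstein distance at depth $O(n^3\log^2n\,\log(n/\delta))$,
although entanglement reaches its maximal order at depth $O(n^2\log^2n)$. This
leaves a factor of about $n$ undecided. We know of no earlier bound in total
variation, which is the distance that controls all experiments on the network at
once.

In this paper we find the whole transition. We will show in
Theorem~\ref{profile} that for every real $\tau$,
\begin{equation}\label{main}
t=\frac{2}{\pi^2}n^2(\log n+\tau)+o(n^2)\quad\Longrightarrow\quad
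d_{\rm TV}(\mu_t,{\rm Haar})\longrightarrow
\operatorname{erf}\Big(\frac{e^{-\tau}}{\sqrt8}\Big).
\end{equation}

To prove this we first bound the relative entropy of a very slightly smoothed
version of $\mu_t$ (Theorem~\ref{entropy}). The natural coupling contracts Fisher
information at only half the correct rate. We recover the factor of two by
comparison with a two-particle ground state, at the cost of an error that
measures the correlation between neighboring rows of the gradient of the
logarithmic density. This correlation is small for a reason of convexity: the
Schatten $4$-norms of the corners of the gradient satisfy a discrete heat
inequality in which it appears as a sink.

The entropy bound locates the cutoff but cannot see the profile. Its use is that
it lets us truncate the density at the exponential of a power of $\log n$.
Representations of large degree then decay fast enough to be discarded. In
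representations of small degree the spectrum is that of free particles, and the
Fourier components of $\mu_t$ turn out to be Hermite polynomials in a single
statistic.

There are precedents on smaller state spaces. For adjacent transpositions,
Wilson~\cite{Wilson} introduced the cosine test functions that we use, and
Lacoin~\cite{Lacoin1} proved cutoff. Lacoin~\cite{Lacoin2} also found a Gaussian
profile for exclusion on the circle. Caputo, Labb\'e and Lacoin~\cite{CLL} proved
cutoff for the adjacent walk on the simplex, which is the dynamics of the squared
moduli in one column of $U_t$, with random updates. These arguments use
monotonicity, for which we have no substitute on $\U(n)$. The plan of reading a
profile from the representations of small degree is that of
Teyssier~\cite{Teyssier}.

Another line of work concerns Kac's walk, in which any two coordinates may
interact. Our killed transport is the infinitesimal form of Oliveira's
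coupling~\cite{Oliveira}. Pillai and Smith~\cite{PS} combined that coupling with
a discrete Malliavin calculus, and our removal of the smoothing follows this
pattern. Liu~\cite{Liu} and Jiang~\cite{Jiang} have since shown that Kac's walk
mixes in order $n^2$ steps. That contracting couplings can give entropy decay is
a theme of Caputo, M\"unch and Salez~\cite{CMS}. Spectral gaps of block walks on
$\U(n)$ are studied by Alon and Puder~\cite{AP}, and a comparison of low spectrum
with free particles was made for the Heisenberg chain by Napi\'orkowski and
Seiringer~\cite{NS}.

\section{The Brickwork Circuit}

We number the modes $1,\dots,n$. A \emph{cut} is an integer $0\le x\le n$,
pictured between modes $x$ and $x+1$. Let $x_t(a)$ be whichever of $a-1,a$ is
congruent to $t$ modulo $2$. The \emph{cells} of layer $t$ are the fibers of
$x_t$, labeled by its values. A cell with label $0<x<n$ is the pair $\{x,x+1\}$,
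and we call $x$ a \emph{gate} of the layer. The other cuts are its \emph{walls}.
Thus the interior walls of layer $t$ are the gates of layers $t\pm1$. The matrix
$g_t$ is Haar distributed on the product $K_t$ of the unitary groups of the
cells.

For example, if $n=5$ the odd layers have cells $\{1,2\},\{3,4\},\{5\}$ with
labels $1,3,5$, and the even layers have cells $\{1\},\{2,3\},\{4,5\}$ with labels
$0,2,4$.

\medbreak
\noindent\textbf{Note:} For us $t$ counts layers, so it is twice the depth
in~\cite{Shou}. We always take $n$ large, and $C,c$ denote positive constants
which may change from line to line.

\medbreak
We fix the notation
\[
t_*=\frac{2}{\pi^2}n^2\log n,\qquad \beta=\cos\frac\pi n,\qquad
\varepsilon=\frac1{\log n},\qquad N=(1+\varepsilon)n,\qquad \kappa=\cos\frac\pi N .
\]
For cuts $x\le y$ let
\[
\psi(x,y)=\cos\frac{\pi x}{N}-\cos\frac{\pi(y+\varepsilon n)}{N},
\qquad\text{so that}\qquad \frac{\varepsilon^2}2\le\psi\le2 .
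\]
For modes $a<b$ let $\psi_t(a,b)=\psi(x_t(a),x_t(b))$. If $B<B'$ are cells of
layer $t$, then the average of $\psi_{t\pm1}$ over $B\times B'$ is $\kappa\psi_t$.
Indeed $x_{t\pm1}$ takes the values $x-1,x+1$ on a pair, while at the ends the
first cosine is even about $0$ and the second about $n$. Call a function $q(a,b)$
of $a<b$ \emph{$t$-flat} if it is constant on each such $B\times B'$ and vanishes
when $a,b$ share a cell. It follows that
\begin{equation}\label{flat}
\sum_{a<b}\psi_t\,q=\kappa\sum_{a<b}\psi_{t-1}\,q\qquad\text{if $q$ is $(t-1)$-flat.}
\end{equation}

Let $\mathfrak g$ be the space of skew-Hermitian matrices, with inner product
$\operatorname{Re}\Tr A^*B$. For a matrix, $|A|$ is the Hilbert--Schmidt norm and
$\|A\|$ the operator norm. Gradients are defined by
$\langle\nabla F(U),A\rangle=\frac{d}{d\theta}F(e^{\theta A}U)|_{\theta=0}$, and
$\Delta$ is the Laplacian. Integrals and $L^p$ norms refer to Haar probability
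measure. This measure satisfies a logarithmic Sobolev inequality~\cite{MM}:
\begin{equation}\label{lsi}
\int f\log f\le\frac Cn\int\frac{|\nabla f|^2}{f}
\qquad\text{for probability densities $f$.}
\end{equation}
We will use two standard consequences~\cite{BGL}. A $1$-Lipschitz function is
within $C_p/\sqrt n$ of its mean in $L^p$, and
$\|e^{C\Delta/n}F\|_4\le\|F\|_2$.

In a unitary representation $\rho$, let $P_t$ be the projection onto the vectors
fixed by $K_t$, and $p_x$ the projection onto those fixed by the $\U(2)$ on modes
$x,x+1$. Then $\E\rho(U_t)=P_t\cdots P_1$. Put $M=P_1P_2P_1$. Since
$(P_t\cdots P_1)^*(P_t\cdots P_1)=M^{t-1}$, a product of $u\ge2$ consecutive
$P_r$ has norm $\|P_2P_1\|^{u-1}$. Let
\[
\mathcal E(\xi)=\sum_{0<x<n}\|(1-p_x)\xi\|^2 .
\]
Each $p_x$ commutes with all but two of the others. So the detectability lemma of
Anshu, Arad and Vidick~\cite{AAV} gives, for $\xi$ fixed by the diagonal torus,
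\begin{equation}\label{detect}
\mathcal E(P_1P_2\xi)\le4\big(\|\xi\|^2-\|P_1P_2\xi\|^2\big).
\end{equation}

Since $K_t$ contains the torus, $P_t$ vanishes on the irreducible representation
$V_\lambda$ unless its highest weight has sum zero. In that case the
\emph{degree} of $\lambda$ is the sum $k$ of its positive entries. A constituent
of a tensor product has degree at most the sum of the degrees. If $E_{ab}$ are
the usual generators of $\mathfrak{gl}_n$, then $-\Delta$ acts by the Casimir
scalar
\begin{equation}\label{casimir}
\Omega=\sum_{a,b}E_{ab}^*E_{ab}=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j),
\qquad nk\le\Omega\le2nk+2k^2 .
\end{equation}

On diagonal matrices, which we identify with vectors, $P_t$ is the average over
cells. The vectors $\cos(\pi jx_1(a)/n)$ with $0\le j<n/2$ form a basis of the
range of $P_1$, and $M$ has eigenvalue $\cos^2(\pi j/n)$ on them. Let $D$ be the
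one with $j=1$, scaled so that $|D|=1$. Then $\Tr D=0$ and $\|D\|\le C/\sqrt n$.
Define
\[
G(U)=n\Tr(DUDU^*).
\]

\section{Why the Profile is Gaussian}

The following reasoning is heuristic, and no proof below depends on it. Under
Haar measure $G$ is close to a standard normal variable. Under $\mu_t$, with $t$
odd, its mean is $n\beta^{t-1}$, which tends to $\alpha=e^{-\tau}$ in the regime
(\ref{main}). The other cosines have died out by then. If fluctuations of
different orders evolved independently, only the shift in $G$ would remain, and
$\mu_t$ would have density
\[
e^{\alpha G-\alpha^2/2}=\sum_k\frac{\alpha^k}{k!}\He_k(G),
\]
where $\He_k$ is the monic Hermite polynomial. The distance between two unit
normal laws with means $0$ and $\alpha$ is $\operatorname{erf}(\alpha/\sqrt8)$.

\section{Killed Transport}

Let $\Pi_t$ be the orthogonal projection of $\mathfrak g$ onto the Lie algebra of
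$K_t$. Define the contractions
\[
Q_tA=g_t(A-\Pi_tA)g_t^{-1},\qquad Q_{[t]}=Q_t\cdots Q_1 .
\]
The parity of the first layer plays no role in the next lemma. Since $Q_t^*$ has
the same law as $Q_t$, the lemma also applies to $Q_{[T]}^*$.

\begin{lemma}\label{smallball}
Let $e^{-n}\le\eta\le1/4$ and $\ell=\log(1/\eta)$. If $|A|=1$ then
\[
\Prob\big(|Q_{[T]}A|^2\ge1-\eta\big)\le\exp\big(Cn\ell-cT\ell^2/n\big).
\]
\end{lemma}

\begin{proof}
Write $A_t=Q_{[t]}A$ and $k_t=|\Pi_tA_{t-1}|^2$, so that
$\sum_{t\le T}k_t=1-|A_T|^2$. Let
\[
h_t(x)=\eta+\sum_{a,b>x}|(A_t)_{ab}|^2,\qquad L_t(x)=\log\big(h_t(x)/\eta\big).
\]
Then $0\le L_t\le\ell+1$, and $L_t(n-1)=L_t(n)=0$ for $t\ge1$. If $y$ is a wall
of layer $t$, then $L_t(y)$ does not depend on $g_t$, and
$L_t(y)\ge L_{t-1}(y)-k_t/\eta$.

If $x$ is a gate, then $h_t(x)-h_t(x+1)=2u^*Ru$. Here $u$ is a uniform unit vector
in $\mathbb C^2$, and $R$ is the Gram matrix of rows $x,x+1$ of $A_{t-1}$,
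restricted to the columns beyond $x+1$. The variable $u^*Ru$ is uniform between
the eigenvalues of $R$, and $2\Tr R=h_t(x-1)-h_t(x+1)$. So $h_t(x)$ is uniform on
a subinterval of $[h_t(x+1),h_t(x-1)]$ with the same midpoint. By convexity of
$1/h$, conditionally on the earlier layers,
\[
\E\,e^{-L_t(x)}\le\exp\Big(-\frac{L_t(x-1)+L_t(x+1)}2-\phi(\delta_x)\Big),
\]
where $\delta_x=\frac12(L_t(x-1)-L_t(x+1))$ and
$\phi(\delta)=\log(\sinh\delta/\delta)$. Different gates are independent.

Put $\delta_0=\frac12(L_t(0)-L_t(1))$ for even $t$, and $\delta_0=0$ for odd $t$.
The $\delta$'s add up to $L_t(0)/2$. Since $\phi$ is convex and$\phi(\delta)\le\delta$,
\[
\delta_0+\sum_x\phi(\delta_x)\ge n\,\phi\big(L_t(0)/2n\big)\ge cL_t(0)^2/n .
\]
Let $\Psi_t$ be the sum of $L_t$ over the gates of layer $t$. Collecting terms at
the walls,
\[
\sum_x\frac{L_t(x-1)+L_t(x+1)}2\ge\Psi_{t-1}-\frac{nk_t}\eta
-\frac{(-1)^t}2L_t(0)+\delta_0 .
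\]
Therefore
\[
\exp\Big(-\Psi_t+\sum_{r\le t}\Big[\frac{cL_r(0)^2}n-\frac{nk_r}\eta
-\frac{(-1)^r}2L_r(0)\Big]\Big)
\]
is a supermartingale, initially at most $1$. The alternating sum is at most
$\ell+1$ in absolute value because $L_r(0)$ decreases, and $\Psi_T\le n(\ell+1)$.
On the event in question $\sum k_r\le\eta$ and $L_r(0)\ge\ell$. Markov's
inequality finishes the proof.
\end{proof}

Applying this $5j$ times with $\eta=1/4$, we obtain for $|A|=1$
\begin{equation}\label{halving}
\Prob\big(|Q_{[T]}A|>2^{-j}\big)\le5je^{-10n}\qquad\text{if }T\ge Cjn^2 .
\end{equation}

\begin{proposition}\label{blocks}
Divide the modes into intervals with lengths between $L$ and $2L$, where $L$ is
large. Let $P_\Lambda$ be the projection onto the vectors fixed by the unitary
groups of all the intervals. If $\xi$ is fixed by the torus then
$\|\xi-P_\Lambda\xi\|^2\le CL^2\mathcal E(\xi)$.
\end{proposition}

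\begin{proof}
The projections for different intervals commute. So it suffices to treat one
interval, whose length we call $n$, and a nontrivial irreducible representation.

Let $\mathsf PF(U)=\E F(U_TU)$. Averaging over a layer produces a function
invariant under that layer, whose gradient is killed by $\Pi_t$. Hence
$\nabla\mathsf PF(U)=\E\,Q_{[T]}^*\nabla F(U_TU)$. By (\ref{halving}) and the
Cauchy--Schwarz inequality,
$\|\nabla\mathsf PF\|_2\le\frac34\|\nabla F\|_2$ for some $T\le Cn^2$. As
$\mathsf P$ commutes with $\Delta$, it follows that $\|P_T\cdots P_1\|\le\frac34$,
so $\|P_2P_1\|\le1-c/n^2$.

For two projections $\|P_1+P_2\|\le1+\|P_2P_1\|$. Thus
$(1-P_1)+(1-P_2)\ge c/n^2$, and on vectors fixed by the torus the left side is at
most $\sum(1-p_x)$.
\end{proof}

Let $W_s$ be Brownian motion on $\U(n)$ with generator $\Delta/2$, started at the
identity and independent of the circuit. Its law is invariant under conjugation.
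Put $s_0=\exp(-\log^5n)$.

\begin{proposition}\label{smooth}
If $t=t_*+O(n^2)$, the total variation distance between the laws of $U_t$ and
$U_tW_{s_0}$ tends to zero.
\end{proposition}

\begin{proof}
Let $q_r(a,b)=\sum\E|(Q_{[r]}e)_{ab}|^2$, summed over an orthonormal basis of
$\mathfrak g$. This is $r$-flat, and on $B\times B'$ it is the average of
$q_{r-1}$. By (\ref{flat}), $\sum\psi_rq_r\le\kappa\sum\psi_{r-1}q_{r-1}$ for
$r\ge2$. So the expected sum of the squared singular values of $Q_{[r]}$ is at
most $4\varepsilon^{-2}n^2\kappa^{r-1}$.

Write $Q_{[t]}=Q''Q'$, where $Q''$ consists of the last $n^2$ layers. For $Q'$ the
bound just found is $O(n\log^2n)$. Hence with probability $1-o(1)$ at most
$n\log^3n$ singular values of $Q'$ exceed $\frac12$. Let $\mathcal N$ be the image
under $Q'$ of the span of their singular vectors.

Put $\eta=\exp(-\log^4n)$ and consider the seminorm
$\nu(A)=(|A|^2-|Q''A|^2)^{1/2}\le|A|$. The unit sphere of $\mathcal N$ has a
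$\frac12\sqrt\eta$-net with $\exp(O(n\log^7n))$ points. By
Lemma~\ref{smallball}, each has $\nu\le\sqrt\eta$ with conditional probability at
most $\exp(-cn\log^8n)$. So with probability $1-o(1)$ we have
$\nu(A)\ge\frac12\sqrt\eta\,|A|$ on $\mathcal N$. Now take any unit vector $A$. If
its component along the remaining singular vectors has norm at least
$\sqrt\eta/16$, then $|Q'A|^2\le1-\eta/400$. Otherwise $\nu(Q'A)\ge\sqrt\eta/6$.
Thus $\|Q_{[t]}\|\le1-c\eta$ with probability $1-o(1)$.

Let $\tilde\Pi_r=\Ad(U_r)^{-1}\Pi_r\Ad(U_r)$ and
$\mathcal M=\sum_{r\le t}\tilde\Pi_r$. Then
$Q_{[t]}=\Ad(U_t)(1-\tilde\Pi_t)\cdots(1-\tilde\Pi_1)$, and telescoping gives
$|A|-|Q_{[t]}A|\le\sum_r|\tilde\Pi_rA|$. So with probability $1-o(1)$ the least
eigenvalue $m$ of $\mathcal M$ is at least $m_0=c\eta^2/t$.

Let $\chi=\min(1,(2m/m_0-1)_+)$. For fixed $A$, consider the vector field on
$K_1\times\dots\times K_t$ that moves $g_r$ to $e^{\theta Y_r}g_r$, where
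\[
Y_r=\chi\,\Pi_r\Ad(U_r)\mathcal M^{-1}A .
\]
To first order it moves $U_t$ to $U_te^{\theta\chi A}$. A unit derivative of
$\mathcal M$ has norm at most $4t$, and $\|\mathcal M^{-1}\|\le2/m_0$ on the
support of $\chi$. So the field is Lipschitz, with divergence at most
$Cnt^2m_0^{-2}|A|\le\eta^{-5}|A|$.

Let $\mu'$ be the law of $U_t$ weighted by $\chi$, so that $\mu_t-\mu'$ is a
positive measure of mass $o(1)$. Integration by parts shows that right
translation by $e^A$ moves $\mu'$ by at most $\eta^{-5}|A|$ in total variation.
Finally $\E|W_s-1|^2=2n(1-e^{-ns/2})\le n^2s$, and $\eta^{-5}n\sqrt{s_0}\to0$.
\end{proof}

\section{The Score}

Fix $s\ge s_0$. Let $X_t=U_tW_s$, and let $f_t$ be its density, which is smooth
and positive. Define the \emph{score}, the entropy and the Fisher information by
\[
v_t=(\nabla\log f_t)(X_t),\qquad H_t=\int f_t\log f_t,\qquad I_t=\E|v_t|^2 .
\]
We write $H_t(s)$ and $I_t(s)$ when $s$ varies. Since $f_t$ solves the heat
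equation in $s$, we have $\partial_sH_t=-I_t/2$.

Differentiating $f_t(U)=\int_{K_t}f_{t-1}(g^{-1}U)\,dg$ gives
\begin{equation}\label{mart}
v_t=\E\big(g_tv_{t-1}g_t^{-1}\bigm|X_t\big).
\end{equation}
In particular $I_t\le I_{t-1}$. For $t\ge1$ the density $f_t$ is left invariant
under $K_t$. Hence $\Pi_tv_t=0$, and the law of $v_t$ is invariant under
conjugation by $K_t$. Given $X_t$, the layer $g_t$ has density
$f_{t-1}(g^{-1}X_t)/f_t(X_t)$ on $K_t$. The expected relative entropy of this
conditional law with respect to Haar measure on $K_t$ is therefore $H_{t-1}-H_t$.

Let $W$ solve the Stratonovich equation $dW=(\circ\,d\Xi)W$, where $\Xi$ is
standard Brownian motion on $\mathfrak g$. Apply It\^o's formula to
$(e^{(s-u)\Delta/2}F)(W_u)$, and use that $\Delta$ commutes with $\nabla$. This
gives Bismut's formula $\E F(W_s)\Xi_s=s\,\E\nabla F(W_s)$, that is,
$v_0=-\E(\Xi_s\mid W_s)/s$. With (\ref{mart}) and $\Pi_tv_t=0$, induction gives
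\begin{equation}\label{bismut}
v_t=-\E\big(Q_{[t]}\Xi_s\bigm|X_t\big)/s,\qquad I_t\le n^2/s .
\end{equation}

\begin{lemma}\label{opnorm}
There is a $t_0\le Cn^2\log\log n$ such that for $t\ge t_0$,
\[
\E\,\|v_t\|^2|v_t|^2\le C\varepsilon^{16}\frac ns\,I_t+e^{-n/2}.
\]
\end{lemma}

\begin{proof}
Let $A=Q_{[t_0]}\Xi_s/s$. Take a $\frac14$-net of at most $9^{2n}$ unit vectors
$\xi\in\mathbb C^n$. Then $\|A\|\le2\max|\langle A,i\xi\xi^*\rangle|$. By
(\ref{halving}) for the adjoint, we may choose $t_0$ so that
$|Q_{[t_0]}^*(i\xi\xi^*)|\le\varepsilon^8$ on the whole net, except with
probability $e^{-5n}$. Given such a circuit, each $\langle A,i\xi\xi^*\rangle$ is
a centered Gaussian of variance at most $\varepsilon^{16}/s$. So with
$Y=10\varepsilon^8\sqrt{n/s}$ we have $\Prob(\|A\|>Y)\le e^{-4n}$.

By (\ref{mart}), (\ref{bismut}) and Jensen's inequality, $\|v_t\|\le Y+Z$, where
\[
\E Z^4\le\E(\|A\|-Y)_+^4\le Cn^4s^{-2}e^{-2n}.
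\]
Also $\E|v_t|^4\le Cn^4s^{-2}$. The Cauchy--Schwarz inequality and $s\ge s_0$ give
the result.
\end{proof}

\section{Corners}

For cuts $x\le y$, let $v[x,y]$ be the submatrix of $v$ with rows $a\le x$ and
columns $b>y$. Put
\[
F_t(x,y)=\E\Tr\big(v_t[x,y]^*v_t[x,y]\big)^2,
\]
which is zero if $x=0$ or $y\ge n$. For a Hermitian $2\times2$ matrix $R$, let
$\delta(R)$ be half the distance between its eigenvalues. This is a seminorm.

If $x$ is a gate of layer $t$ and $y>x$, let $R_t(x,y)$ be the Gram matrix of rows
$x,x+1$ of $v_t$, restricted to the columns $b>y$. Write
$\delta_t(x,y)=\delta(R_t(x,y))$, and let
\[
m_t=\E\sum_{\text{gates }x}\Big(\delta_t(x,x+1)^2
+\frac1n\sum_{\text{walls }y>x+1}\delta_t(x,y)^2\Big).
\]
Reversing the order of the modes and exchanging rows with columns gives a mirror
image $m_t'$. It involves the Gram matrices of columns $x,x+1$, restricted to
initial segments of rows.

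\begin{lemma}\label{corners}
Let $S$ be the maximum of $\E\|v_t\|^2|v_t|^2$ over $r\le t\le r+n^2$. Then
\[
\sum_{r<t\le r+n^2}(m_t+m_t')\le CnS .
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $m_t$. If $x,y$ are walls of layer $t$, then
conjugation by $g_t$ preserves the singular values of the corner. So (\ref{mart})
and convexity give
\begin{equation}\label{jensen}
F_t(x,y)\le F_{t-1}(x,y).
\end{equation}
Next let $x$ be a gate and $y>x$. Write the corner at $(x-1,y)$ as $V$, and the
next two rows as $Z$, so that $R=R_t(x,y)=ZZ^*$. By invariance of the law of $v_t$
we may replace row $x$ by $u^*Z$, with $u$ a uniform unit vector. The trace
defining $F_t(x,y)$ becomes
\[
\Tr(V^*V)^2+2u^*ZV^*VZ^*u+(u^*Ru)^2 .
\]
Since $\E(u^*Ru)^2=\frac12\Tr R^2-\frac23\delta(R)^2$, we obtain
\begin{equation}\label{sink}
F_t(x,y)=\tfrac12\big(F_t(x-1,y)+F_t(x+1,y)\big)-\tfrac23\E\,\delta_t(x,y)^2 .
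\end{equation}
There is a mirror identity in the second variable.

At a gate the $(x,x+1)$ entry of $v_t$ vanishes. Expanding the trace then shows
that
\[
F_t(x,x)=F_t(x-1,x)+F_t(x,x+1)-F_t(x-1,x+1).
\]
Substituting (\ref{sink}) and its mirror image,
\[
F_t(x,x)\le\tfrac12\big(F_t(x-1,x-1)+F_t(x+1,x+1)\big)-\tfrac23\E\,\delta_t(x,x+1)^2 .
\]
Sum over the gates and use (\ref{jensen}). The sum of $F_t(x,x)$ over the gates of
layer $t$ decreases at each step by at least
$\frac23\sum_x\E\,\delta_t(x,x+1)^2$, and at time $r$ it is at most $nS$. This
bounds the first part of $m_t$.

For gates $x<y$, the mirror identity followed by (\ref{sink}) gives
\[
F_t(x,y)\le\tfrac14\sum_{\pm,\pm}F_t(x\pm1,y\pm1)-\tfrac13\E\,\delta_t(x,y+1)^2 .
\]
Let $\mathcal F_t$ be the sum of $F_t(x,y)$ over such pairs. On the right, a pair
of walls $(x',y')$ occurs at most four times. It occurs at most three times if
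$y'=x'+2$, and at most once if $y'=x'$. Hence by (\ref{jensen})
\[
\mathcal F_t+\tfrac13\sum_{x<y}\E\,\delta_t(x,y+1)^2\le\mathcal F_{t-1}
+\tfrac14\sum_{x'}\big(F_t(x',x')-F_t(x',x'+2)\big).
\]
Deleting a set of columns of total squared norm $z$ from a submatrix of $v$ lowers
our trace by at most $2\|v\|^2z$. So the last sum is at most $2S$. Since
$\mathcal F_r\le n^2S$, summing over $t$ bounds the second part of $m_t$.
\end{proof}

\section{Decay of Entropy}

\begin{lemma}\label{onelayer}
For $t\ge2$,
\[
(2-\kappa)I_t\le\kappa I_{t-1}
+\frac{C}{\varepsilon^4n}\sqrt{(H_{t-1}-H_t)(m_t+m_t')} .
\]
\end{lemma}

\begin{proof}
Let $q_t(a,b)=\E|(v_t)_{ab}|^2$. This is $t$-flat, and $I_t=2\sum_{a<b}q_t$. Put
$w=g_t^{-1}v_tg_t$. For cells $B<B'$ of layer $t$, equation (\ref{mart}) gives
\[
2\sum_{B\times B'}q_t=2\,\E\operatorname{Re}\sum_{B\times B'}\bar w_{ab}(v_{t-1})_{ab}
\le\sum_{B\times B'}\Big(\frac{\psi_t}{\psi_{t-1}}q_{t-1}
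+\frac{\psi_{t-1}}{\psi_t}\E|w_{ab}|^2\Big).
\]
Sum over $B<B'$. By (\ref{flat}), applied to $q_{t-1}/\psi_{t-1}$, the first terms
contribute at most $\kappa I_{t-1}/2$.

For the second terms write $\psi_{t-1}(a,b)=\kappa\psi_t(a,b)+e(a)+e'(b)$, where
$e$ and $e'$ come from the two cosines. Each is at most $\pi/n$ in size and takes
opposite values on the two modes of a gate. Moreover $e$ vanishes on the cell
labeled $0$, and $e'$ on the cell labeled $n$. The term $\kappa\psi_t$ contributes
$\kappa I_t/2$. What remains is $\E\sum_xZ_x$, summed over gates, where
\[
Z_x=e(x)\sum_{b>x+1}\frac{|w_{xb}|^2-|w_{x+1,b}|^2}{\psi_t(x,b)}
+\text{(its mirror image)} .
\]

Condition on $X_t$, which fixes $v_t$. Since $\psi_t$ is constant on cells, $Z_x$
depends only on the block of $g_t$ at $x$. If $u,u'$ are the columns of that
block, the displayed sum is $u^*\Gamma u-u'^*\Gamma u'$. By partial summation,
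\[
\Gamma=\frac{R_t(x,x+1)}{\psi(x,x+2)}+\sum_{\text{walls }x+1<y<n}
\Big(\frac1{\psi(x,y+1)}-\frac1{\psi(x,y-1)}\Big)R_t(x,y),
\]
except that $\Gamma=0$ if $x=n-1$. The sum thus has Haar mean zero and is at most
$2\delta(\Gamma)$ in size. The first coefficient in $\Gamma$ is at most
$2\varepsilon^{-2}$, and the others are at most $C\varepsilon^{-4}/n$ in size.
Therefore $|Z_x|\le b_x$, where $b_x$ is a function of $X_t$ and
\[
\E\sum_xb_x^2\le C\varepsilon^{-8}n^{-2}(m_t+m_t') .
\]

If $g_t$ were Haar distributed given $X_t$, the $Z_x$ would be independent and
centered, and $\exp(\theta\sum Z_x)$ would have mean at most
$\exp(\theta^2\sum b_x^2/2)$. By the entropy inequality for the true conditional
law,
\[
\theta\,\E\sum Z_x\le H_{t-1}-H_t+\tfrac12\theta^2\,\E\sum b_x^2\qquad(\theta>0).
\]
Optimizing in $\theta$ gives the lemma.
\end{proof}

\begin{theorem}\label{entropy}
For $t\le n^2\log n$ we have
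\[
H_t(s_0)\le(\log n)^C\,n^2e^{-\pi^2t/n^2}+Cn^{-2}.
\]
\end{theorem}

\begin{proof}
Write $\mathsf H_t=H_t(s_0)$. By (\ref{lsi}) and (\ref{bismut}),
$H_t(n^3)\le Cn^{-2}$. Hence
\begin{equation}\label{debruijn}
0\le\mathsf H_t-\frac12\int_{s_0}^{n^3}I_t(s)\,ds\le Cn^{-2},
\qquad \mathsf H_0\le n^2\log^5n .
\end{equation}
Let $T=n^2$ and $\varrho=(\kappa/(2-\kappa))^T=e^{-\pi^2}(1+O(\varepsilon))$. For
$r\ge t_0$, iterate Lemma~\ref{onelayer} from $r$ to $r+T$. The entropy
differences add up to at most $H_r(s)\le\mathsf H_r$. So the Cauchy--Schwarz
inequality and Lemmas~\ref{opnorm} and~\ref{corners} give, for $s_0\le s\le n^3$,
\[
I_{r+T}(s)\le\varrho\,I_r(s)+C\varepsilon^4\sqrt{\mathsf H_r\,I_r(s)/s}+e^{-n/5}.
\]
Now integrate over $s$. We have
\[
\int_{s_0}^{n^3}\sqrt{I_r(s)/s}\;ds\le\sqrt{2\mathsf H_r\log(n^3/s_0)}
\le2\varepsilon^{-5/2}\sqrt{\mathsf H_r}.
\]
With (\ref{debruijn}) this yields
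\[
\mathsf H_{r+T}\le e^{-\pi^2}(1+C\varepsilon)\mathsf H_r+Cn^{-2}.
\]
At most $\log n$ iterations are needed, so the factors $1+C\varepsilon$ have
bounded product. Since $\mathsf H_t$ decreases, the first $t_0$ layers cost only a
power of $\log n$.
\end{proof}

\section{Representations of Large Degree}

\begin{proposition}\label{large}
On an irreducible representation of degree $k\ge1$,
\[
\|P_2P_1\|\le1-\frac{c\sqrt{\min(k,n)}}{n^2}.
\]
\end{proposition}

\begin{proof}
By (\ref{detect}) it is enough to show that
$\mathcal E=\mathcal E(\xi)\ge c\sqrt{\min(k,n)}/n^2$ for every unit vector $\xi$
of weight zero. We may assume $\mathcal E\le n^{-3/2}$.

The positive operators $N_{ab}=E_{ab}^*E_{ab}/\Omega$ add up to $1$. Put
$q(a,b)=\langle\xi,N_{ab}\xi\rangle$. Since $\xi$ has weight zero, $q$ is
symmetric and vanishes on the diagonal. So the numbers $r_a=\sum_{b>a}q(a,b)$ add
up to $\frac12$, and $r_n=0$. Let
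\[
O_x=\sum_{b>x+1}(N_{xb}-N_{x+1,b}),\qquad e_x=\|(1-p_x)\xi\|,\qquad
\Gamma=\sum_x\|O_x\xi\|^2 .
\]
The transposition of $x$ and $x+1$ changes the sign of $O_x$, so $p_xO_xp_x=0$.
Also $\|O_x\|\le1$ and $E_{x,x+1}p_x=0$. Hence
\[
r_x-r_{x+1}=\langle\xi,O_x\xi\rangle+q(x,x+1)\le2e_x\|O_x\xi\|+2e_x^2 .
\]
Some $r_a$ is at least $1/2n$, and so
\begin{equation}\label{current}
\frac1{2n}\le2\sqrt{\mathcal E\Gamma}+2\mathcal E .
\end{equation}

It remains to bound $\Gamma$. Let $\mathcal I$ be a set of modes not containing
$a$. From $[E_{ab},E_{b'a}]=\delta_{bb'}E_{aa}-E_{b'b}$ we get, with $b,b'$
running over $\mathcal I$,
\[
\Omega^2\Big\|\sum_bN_{ab}\xi\Big\|^2=\sum_{b,b'}\|E_{ab}E_{ab'}\xi\|^2
+\sum_b\|E_{ab}\xi\|^2-\sum_{b,b'}\langle E_{ab}\xi,E_{b'b}E_{ab'}\xi\rangle .
\]
By the Cauchy--Schwarz inequality the last sum is at most
$\sqrt{n\Omega}\sum_b\|E_{ab}\xi\|^2$ in absolute value. Since $\Omega\ge nk$, it
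follows that
\[
\Gamma\le4\Gamma_0+8k^{-1/2},\qquad
\Gamma_0=\Omega^{-2}\sum_{a,b,b'}\|E_{ab}E_{ab'}\xi\|^2 .
\]

The map $J\xi=\Omega^{-1}(E_{ab}E_{a'b'}\xi)_{a,b,a',b'}$ is an equivariant
isometry into a tensor product. We have $\Gamma_0=\|\Pi J\xi\|^2$, where $\Pi$
retains the components with $a=a'$. Use Proposition~\ref{blocks} with
$L=\lceil\sqrt n\rceil$. Averaging $\Pi$ over the unitary groups of the intervals
gives $(1+{\rm swap})/(L'+1)$ when $a,a'$ lie in one interval of length $L'$, and
zero otherwise. So $\|\Pi JP_\Lambda\xi\|^2\le2/L$, and
\[
\Gamma_0\le4/L+CL^2\mathcal E\le Cn^{-1/2}.
\]
Thus $\Gamma\le C/\sqrt{\min(k,n)}$, and (\ref{current}) gives the claim.
\end{proof}

\section{Representations of Small Degree}

In this section $k\le(\log n)^A$, where $A$ is arbitrary but fixed, and all
estimates are uniform in $k$. Let
\[
\V_k=(\mathbb C^n)^{\otimes k}\otimes(\overline{\mathbb C^n})^{\otimes k}.
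\]
Its constituents have degree at most $k$. Let $\V_k^0$ be the sum of those of
degree exactly $k$.

For $d\in\mathbb C^n$ and $1\le i\le k$, let $\iota_i(d):\V_{k-1}\to\V_k$ insert
$\sum_ad_a\,e_a\otimes\bar e_a$ in the last factor $\mathbb C^n$ and the $i$-th
conjugate factor. Then
\begin{equation}\label{gram}
\iota_i(d)^*\iota_i(d')=\langle d,d'\rangle,\qquad
\|\iota_i(d)^*\iota_{i'}(d')\|\le\max_a|d_ad'_a|\quad(i\ne i').
\end{equation}
Indeed the second operator multiplies one factor by $\bar dd'$ and permutes the
factors. Comparing degrees, $\iota_i(d)^*$ maps $\V_k^0$ into $\V_{k-1}^0$, and it
kills $\V_k^0$ when $d$ is constant.

\begin{lemma}\label{insert}
With the maximum taken over the gates of layer $t$,
\[
\|P_t\iota_i(d)w-\iota_i(P_td)P_tw\|\le\max_x|d_x-d_{x+1}|\cdot\|w-P_tw\| .
\]
\end{lemma}

\begin{proof}
Write $d=P_td+\sum_x\frac12(d_x-d_{x+1})\sigma_x$, where $\sigma_x=e_x-e_{x+1}$.
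The first term is fixed by $K_t$ and produces $\iota_i(P_td)P_tw$. The vector
$\sigma_x$ is fixed by the other gates of the layer, and $p_x\sigma_x=0$. So in
$P_t\iota_i(\sigma_x)w$ we may replace $w$ by
$w_x=(1-p_x)\prod_{x'\ne x}p_{x'}w$. The $w_x$ are mutually orthogonal components
of $w-P_tw$. The vectors $P_t\iota_i(\sigma_x)w_x$ are also orthogonal, since their
inserted indices lie in different cells, and they have norms at most
$\sqrt2\|w_x\|$.
\end{proof}

Let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $M$ on $\V_k^0$. Let
$\nu_1^0\ge\nu_2^0\ge\cdots$ list the products $\prod_{i=1}^k\cos^2(\pi j_i/n)$,
each repeated $k!$ times and followed by zeros. Here $(j_1,\dots,j_k)$ runs over
all sequences with $1\le j_i<n/2$.

\begin{proposition}\label{free}
If $T=\lfloor n^{1.9}\rfloor$ then $\nu_r^T\le(\nu_r^0)^T+Ckn^{-0.15}$ for all $r$.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let
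$L=\lfloor n^{0.8}\rfloor$. Divide the modes into $R\le n/L$ intervals as in
Proposition~\ref{blocks}, each a union of cells of layer $1$. By (\ref{detect})
and the spectral theorem,
\[
\mathcal E(M^T\xi)\le4\big(\|M^{T-1}\xi\|^2-\|M^T\xi\|^2\big)\le4\|\xi\|^2/T .
\]
Proposition~\ref{blocks} then gives
\begin{equation}\label{step1}
\|M^T(1-P_\Lambda)\|=\|(1-P_\Lambda)M^T\|\le CL/\sqrt T\le Cn^{-0.15}.
\end{equation}

Let $d^1,\dots,d^R$ be the normalized indicators of the intervals, $\mathcal D$
their span, and $\mathcal D_0$ the subspace of vectors with sum zero. Define
\[
\mathcal A:\mathcal D\otimes\mathbb C^k\otimes\V_{k-1}\to\V_k,\qquad
d\otimes e_i\otimes w\mapsto\iota_i(d)w .
\]
By (\ref{gram}), $\|\mathcal A^*\mathcal A-1\|\le k/L$. By the first fundamental
theorem of invariant theory, the range of $P_\Lambda$ is spanned by tensors in
which every factor is paired with a conjugate factor through some $d^\ell$. It is
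therefore contained in the range of $\mathcal A$, and
\begin{equation}\label{step2}
\|P_\Lambda-\mathcal A\mathcal A^*P_\Lambda\|\le k/L .
\end{equation}
Moreover $\mathcal A^*P_\Lambda$ maps $\V_k^0$ into
$\mathcal D_0\otimes\mathbb C^k\otimes\V_{k-1}^0$.

Apply the layers successively to $d^\ell$. Its jumps across the walls evolve by
the simple random walk killed at $0$ and $n$. Initially there are at most two, of
size at most $L^{-1/2}$, so after $r$ layers all are at most $C(Lr)^{-1/2}$. When
the layers are applied to $w$, the squared norms of the removed parts add up to at
most $\|w\|^2$. So Lemma~\ref{insert} and the Cauchy--Schwarz inequality give
\[
\|M^T\iota_i(d^\ell)-\iota_i(M^Td^\ell)M^T\|\le C\sqrt{(\log n)/L}.
\]
The entries of $M^Td^\ell$ are at most $L^{-1/2}$. Summing over the $kR$ pairs
$(i,\ell)$ and using (\ref{gram}) again, we find that
\begin{equation}\label{step3}
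\|M^T\mathcal Az\|\le\|\Theta z\|+C\sqrt{kR(\log n)/L}\;\|z\|,\qquad
\Theta=M^T\otimes1\otimes M^T .
\end{equation}

Together (\ref{step1}), (\ref{step2}) and (\ref{step3}) show that for
$\xi\in\V_k^0$,
\[
\|M^T\xi\|\le\|\Theta\mathcal A^*P_\Lambda\xi\|+Cn^{-0.15}\|\xi\| .
\]
By the min--max principle, $\nu_r^T$ exceeds by at most $Cn^{-0.15}$ the $r$-th
eigenvalue of $\Theta$ on the tensor product of the vectors of sum zero,
$\mathbb C^k$ and $\V_{k-1}^0$. The nonzero eigenvalues of $\Theta$ are products
of a number $\cos^{2T}(\pi j/n)\le1$ with an eigenvalue of $M^T$ on $\V_{k-1}^0$,
each repeated $k$ times. This completes the induction.
\end{proof}

Let $f_{t,k}$ be the component of degree $k$ in the Fourier expansion of the
measure $\mu_t$. Thus
$\|f_{t,k}\|_2^2=\sum\dim V_\lambda\cdot\Tr_{V_\lambda}M^{t-1}$, summed over
$\lambda$ of degree $k$.

\begin{proposition}\label{small}
In degree $k$ we have $\|P_2P_1\|\le e^{-4k/n^2}$. If $t=t_*+O(n^2)$ then
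\[
\|f_{t,k}\|_2^2\le(1+o(1))\frac{(n\beta^t)^{2k}}{k!}.
\]
\end{proposition}

\begin{proof}
A weight $\lambda$ of degree $k$ is determined by its positive and negative parts,
which are partitions $\lambda^\pm$ of $k$. Let $m_\pm$ be their numbers of
standard tableaux. Then $V_\lambda$ occurs in
$V_{\lambda^+}\otimes V_{\lambda^-}^*$, hence at least $m_+m_-$ times in $\V_k^0$.
The first assertion follows from Proposition~\ref{free} with $r=1$, because
$\nu_1^0\le e^{-\pi^2k/n^2}$ and $n^{-0.15}=o(T/n^2)$.

The hook content formula gives $\dim V_\lambda\le m_+m_-(n+k)^{2k}/k!^2$.
Therefore
\[
\|f_{t,k}\|_2^2\le\frac{(n+k)^{2k}}{k!^2}\sum_r\nu_r^{t-1}.
\]
If $(\nu_r^0)^T\ge\frac12$, then $\nu_r^{t-1}\le(1+o(1))(\nu_r^0)^{t-1}$, since
$kn^{-0.15}t/T\to0$. These terms contribute at most
\[
(1+o(1))\,k!\Big(\sum_{1\le j<n/2}\cos^{2t-2}\frac{\pi j}n\Big)^k
=(1+o(1))\,k!\,\beta^{2kt}.
\]
For the other terms $\nu_r^T\le\frac23$, and there are at most $n^{2k}$ of them.
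They contribute at most $\exp(-n^{0.1})$, which is negligible beside $\beta^{2kt}$.
\end{proof}

\section{Evaluation of the Profile}

We can now prove our main result.

\begin{theorem}\label{profile}
Let $\tau\in\mathbb R$ and $t=\frac2{\pi^2}n^2(\log n+\tau)+o(n^2)$. Then as
$n\to\infty$,
\[
d_{\rm TV}(\mu_t,{\rm Haar})\longrightarrow
\operatorname{erf}\big(e^{-\tau}/\sqrt8\big).
\]
\end{theorem}

The distance is nonincreasing in $t$, so we may assume that $t$ is odd. Put
$\alpha=e^{-\tau}$, so that $n\beta^t\to\alpha$. Constants may now depend on
$\tau$. The normal approximation in the next lemma uses the eigenfunction
criterion of Meckes~\cite{Meckes}, in the form of a computation with Hermite
polynomials.

\begin{lemma}\label{hermite}
Under Haar measure all moments of $G$ converge to those of a standard normal
variable. For each fixed $k$,
\[
\big\|f_{t,k}-\alpha^k\He_k(G)/k!\big\|_2\longrightarrow0 .
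\]
\end{lemma}

\begin{proof}
The function $G$ is a matrix coefficient of the adjoint representation on
traceless matrices. So $\Delta G=-2nG$ and $\int G^2=n^2/(n^2-1)$. It is
$C\sqrt n$-Lipschitz, hence bounded in every $L^p$. The function
$|\nabla G|=n|[D,UDU^*]|$ is $C$-Lipschitz, and its square has mean $2n\int G^2$.
By concentration, $|\nabla G|^2/2n\to1$ in every $L^p$. Hermite's equation now
gives
\[
(\Delta+2nk)\He_k(G)=\big(|\nabla G|^2-2n\big)\He_k''(G)=o(n)\qquad\text{in }L^2 .
\]
By (\ref{casimir}), the components of $\He_k(G)$ of degree less than $k$ tend to
zero in $L^2$. In particular $\int\He_k(G)\to0$ for $k\ge1$, which proves the
first assertion. Let $Y_k$ be the component of degree $k$ of $G^k$, which is also
that of $\He_k(G)$. Then $\|Y_k-\He_k(G)\|_2\to0$ and $\|Y_k\|_2^2\to k!$.

Let $\varphi$ be the projection of $D^{\otimes k}\in\V_k$ onto $\V_k^0$, so that
$Y_k(U)=n^k\langle\varphi,\rho(U)\varphi\rangle$. The mean of the Casimir operator
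in the unit vector $D^{\otimes k}$ is exactly $2nk$, since $[A,D]$ is orthogonal
to $D$ for every $A$. By (\ref{casimir}) this forces $\|\varphi\|\to1$.

Neighboring entries of $D$ and of $P_2D$ differ by $O(n^{-3/2})$, and a layer
moves their tensor powers by $O(1/n)$. Repeated use of Lemma~\ref{insert} gives
$MD^{\otimes k}=\beta^{2k}D^{\otimes k}+O(n^{-5/2})$. The same holds for
$\varphi$. By Jensen's inequality for the spectral measure of $M$,
\[
\int Y_k\,d\mu_t=n^k\big\langle\varphi,M^{(t-1)/2}\varphi\big\rangle
\ge n^k\|\varphi\|^2\big(\beta^{2k}-O(n^{-5/2})\big)^{(t-1)/2}=\alpha^k+o(1).
\]
The left side is $\langle f_{t,k},Y_k\rangle$. Expanding
$\|f_{t,k}-\alpha^kY_k/k!\|_2^2$ and using Proposition~\ref{small}, we see that it
tends to zero.
\end{proof}

\begin{lemma}\label{truncate}
There is an $A$ such that, with $k_n=\lfloor(\log n)^A\rfloor$, the signed measure
$\mu_t-\sum_{k\le k_n}f_{t,k}\,dU$ tends to zero in total variation.
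\end{lemma}

\begin{proof}
Let $u=\lceil C_0n^2\rceil$, with $C_0$ to be chosen. Let $f$ be the density of
$U_{t-u}W_{s_0}$, and let $\mathsf P$ be convolution by the last $u$ layers. By
Proposition~\ref{smooth} we may replace $\mu_t$ by $\mathsf Pf$.

By Theorem~\ref{entropy}, $\int f\log f\le(\log n)^{C_1}$ for some $C_1\ge1$. Write
$f=f'+f''$, where $f''$ is the restriction of $f$ to the set on which
$\log f>(\log n)^{C_1+1}$. Then
\[
\int f''\le\frac2{\log n},\qquad \|f'\|_2\le\exp\big((\log n)^{C_1+1}\big).
\]
Take $A=2C_1+4$. Use superscripts $\le$ and $>$ for the parts of degree at most
$k_n$ and greater than $k_n$. By Proposition~\ref{large},
\[
\|(\mathsf Pf')^>\|_2\le\exp\big(-c(\log n)^{C_1+2}\big)\|f'\|_2\longrightarrow0 .
\]

Next let $p$ have degree at most $k_n$ and $\|p\|_2=1$, and put $q=\mathsf P^*p$.
By Proposition~\ref{small} the component of $q$ of degree $j$ has $L^2$ norm at
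most $e^{-3C_0j}$. By hypercontractivity and (\ref{casimir}), its $L^4$ norm is
larger by a factor of at most $e^{Cj}$. So we can choose $C_0$ such that
$\|q\|_4\le2$.

Now $|q|^2$ has degree at most $2k_n$. The part of $f$ of degree at most $2k_n$ is
bounded in $L^2$, by Proposition~\ref{small} at time $t-u$, since smoothing only
decreases Fourier components. Thus $\int|q|^2f\le C$, and
\[
|\langle\mathsf Pf'',p\rangle|=|\langle f'',q\rangle|
\le\Big(\int f''\Big)^{1/2}\Big(\int|q|^2f\Big)^{1/2}\le\frac C{\sqrt{\log n}} .
\]
Hence $\|(\mathsf Pf'')^\le\|_2\to0$. It follows that
\[
\|\mathsf Pf-(\mathsf Pf)^\le\|_1\le\|\mathsf Pf''\|_1+\|(\mathsf Pf'')^\le\|_2
+\|(\mathsf Pf')^>\|_2\longrightarrow0 .
\]
Finally $(\mathsf Pf)^\le$ is obtained from $\sum_{k\le k_n}f_{t,k}$, which is
bounded in $L^2$, by multiplying its components by $e^{-s_0\Omega/2}$. These
factors tend to $1$ uniformly.
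\end{proof}

It remains to assemble these facts. Fix $k_0$. By Proposition~\ref{small}, the
terms with $k_0<k\le k_n$ have total squared $L^2$ norm at most
$\sum_{k>k_0}\alpha^{2k}/k!+o(1)$. By Lemma~\ref{hermite},
\[
\int\Big|\sum_{k\le k_0}f_{t,k}-1\Big|\longrightarrow
\E\Big|\sum_{k\le k_0}\frac{\alpha^k}{k!}\He_k(Z)-1\Big|,
\]
where $Z$ is a standard normal variable. Letting $k_0\to\infty$ and using
Lemma~\ref{truncate}, we conclude that
\[
d_{\rm TV}(\mu_t,{\rm Haar})\longrightarrow
\tfrac12\,\E\big|e^{\alpha Z-\alpha^2/2}-1\big|
=\operatorname{erf}\big(\alpha/\sqrt8\big).
\]
This proves Theorem~\ref{profile}.

\begin{thebibliography}{99}

\bibitem{AA} S. Aaronson and A. Arkhipov. The computational complexity of linear
optics. \emph{Theory Comput.} 9 (2013).

\bibitem{AP} G. Alon and D. Puder. Aldous-type spectral gaps in unitary groups.
arXiv:2603.00353.

\bibitem{AAV} A. Anshu, I. Arad and T. Vidick. Simple proof of the detectability
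lemma and spectral gap amplification. \emph{Phys. Rev. B} 93 (2016), 205142.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of
Markov Diffusion Operators}. Springer, 2014.

\bibitem{CLL} P. Caputo, C. Labb\'e and H. Lacoin. Mixing time of the adjacent
walk on the simplex. \emph{Ann. Probab.} 48 (2020).

\bibitem{CMS} P. Caputo, F. M\"unch and J. Salez. Entropy and curvature: beyond
the Peres--Tetali conjecture. arXiv:2401.17148.

\bibitem{Jiang} Y. Jiang. Resolvent characteristics and quadratic mixing of Kac's
walk on $SO(n)$. arXiv:2609.08018.

\bibitem{Lacoin1} H. Lacoin. Mixing time and cutoff for the adjacent transposition
shuffle and the simple exclusion. \emph{Ann. Probab.} 44 (2016).

\bibitem{Lacoin2} H. Lacoin. The cutoff profile for the simple exclusion process
on the circle. \emph{Ann. Probab.} 44 (2016).

\bibitem{Liu} T. Liu. Kac's walk on rotation matrices mixes in $\Theta(n^2)$
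steps: a proof discovered with AI. arXiv:2608.29403.

\bibitem{Meckes} E. Meckes. On the approximate normality of eigenfunctions of the
Laplacian. \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{MM} E. Meckes and M. Meckes. Spectral measures of powers of random
matrices. \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{NS} M. Napi\'orkowski and R. Seiringer. Free energy asymptotics of the
quantum Heisenberg spin chain. \emph{Lett. Math. Phys.} 111 (2021).

\bibitem{Oliveira} R. I. Oliveira. On the convergence to equilibrium of Kac's
random walk on matrices. \emph{Ann. Appl. Probab.} 19 (2009).

\bibitem{PS} N. S. Pillai and A. Smith. Kac's walk on rotation matrices mixes in
$n^2\log n$ steps. arXiv:2604.23828.

\bibitem{Shou} L. Shou, J. T. Iosue, Y.-X. Wang, V. Galitski and A. V. Gorshkov.
Depth dependence of entanglement and circuit complexity in random linear optical
networks. arXiv:2604.14277.

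\bibitem{Teyssier} L. Teyssier. Limit profile for random transpositions.
\emph{Ann. Probab.} 48 (2020).

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling
Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).

\end{thebibliography}
\end{document}
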